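\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\K{\mathcal{K}}
\def\one{\mathbf{1}}

\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\supp}{Supp}

\begin{document}

\title[Khovanov homology in twist families]{The eventual shape of Khovanov homology in twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}

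\begin{abstract}
Let $L$ be a link, and let $L_n$ be obtained from $L$ by inserting $n_1,\dots,n_s$ full twists of the same handedness in $s$ bundles, each with any number of strands. We prove that the Khovanov homology of $L_n$ has an eventually linear shape. Its Poincar\'e polynomial obeys a recurrence of the same order as the Jones polynomial, with explicit characteristic roots, and one integer annihilates the torsion of the whole family.
\end{abstract}

\maketitle

\section{Introduction}

The Jones polynomials of the links obtained by inserting $n$ full twists in $k$ parallel strands satisfy a linear recurrence in $n$ of order $\lfloor k/2\rfloor+1$. The reason is that the full twist is central in the Temperley--Lieb algebra and has that many eigenvalues (cf. \cite{CK}). For Khovanov homology \cite{Kh}, the known general counterpart is stabilization: near the two ends of its range of homological degrees, the homology converges after a shift (cf. \cite{St,Ro1,Ro2,Wi}). The limit at the first end has been studied further in \cite{GOR,Ho}.

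More is known when there are few strands. See \cite{Lo} for the width under twisting of two strands, \cite{Tu} for the torus links on three strands, and \cite{Ke} for partial computations on four. We ask what the \emph{entire} table of Khovanov homology looks like for arbitrary $k$. Anokhina and Morozov \cite{AM} asked whether the Poincar\'e polynomials obey an ``evolution'' formula, as the Jones polynomials do, and proposed such formulas for torus knots on few strands. Families with two-strand twists are treated in \cite{DPP,AMP}. The skein exact sequence does not decide the question, since the ranks of its connecting maps are unknown. To our knowledge it has remained open, even for the torus links on a fixed number $k\ge5$ of strands.

We answer it for every link, every number of strands and every coefficient field. We also allow several twist regions at once, provided that they turn the same way.

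Fix a diagram $L$ of an oriented link and $s$ disjoint boxes in it. The $i$-th box is crossed by $k_i\ge1$ parallel strands, $a_i$ in one direction and $b_i=k_i-a_i$ in the other. For $n\in\NN^s$, the link $L_n$ is obtained by inserting $n_i$ right-handed full twists in the $i$-th box. For $0\le p\le k_i/2$, put
\[
\gamma_{i,p}=\big(2p(k_i-p)-2a_ib_i,\ \ k_i(k_i-1)+2p(k_i-p+1)-6a_ib_i\big)\in\ZZ^2 ,
\]
and let $\lambda_{i,p}$ be the monomial in $t,q$ with this exponent. When $s=1$ we omit the index $i$. For a field $K$ we write
\[
P_n=\sum_{h,j}\dim_K\Kh^{h,j}(L_n;K)\,t^hq^j ,
\]
and $\supp P_n\subseteq\ZZ^2$ for the set of exponents that occur. With one twist region, our main result reads as follows.

\begin{theorem}[see Theorem \ref{thm.shape}]\label{thm.intro1}
Assume $s=1$. There are finitely many points $u_\nu\in\ZZ^2$, integers $m_\nu$, and subsets $E_\nu\subseteq\{0,\dots,\lfloor k/2\rfloor\}$ with $1\le|E_\nu|\le3$, such that for $n\gg0$
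\[
\supp P_n=\bigcup_\nu\Big\{u_\nu+\sum_{p\in E_\nu}c_p\gamma_p\ \Big|\ c_p\in\NN,\ \sum_{p\in E_\nu}c_p=n-m_\nu\Big\}.
\]
\end{theorem}

The table is thus a union of a fixed number of points, segments and triangles, each growing linearly with $n$. The directions of growth depend on $k$, $a$ and $b$ only.

The method is the one by which Bagheri, Chardin and H\`a \cite{BCH} described the Betti tables of powers of ideals. They regard all the tables as strands of one finitely generated multigraded module over a polynomial ring. They then read off its support from an initial module and a Stanley decomposition. In their setting the polynomial ring is supplied by the generators of the ideals. Our work consists in finding a polynomial ring that acts on a twist family, and in proving finite generation. Let $L^*$ denote the mirror image of $L$, and $\epsilon_1,\dots,\epsilon_s$ the standard basis of $\ZZ^s$.

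\begin{theorem}[Theorem \ref{thm.multi}]\label{thm.intro2}
Let $R$ be a commutative Noetherian ring. Then $\bigoplus_{n\in\NN^s}\Kh(L_n^*;R)$ is a finitely generated $\ZZ^2\times\ZZ^s$-graded module over the polynomial ring $R[x_{i,p}\mid 1\le i\le s,\ 0\le p\le k_i/2]$, where $\deg x_{i,p}=(-\gamma_{i,p},\epsilon_i)$.
\end{theorem}

We prove this first for one region, in Section \ref{sec.one}. Section \ref{sec.several} treats several regions and derives the numerical consequences.

\begin{theorem}[Corollary \ref{cor.evolution} and Theorem \ref{thm.torsion}]\label{thm.intro3}
\leavevmode
\begin{enumerate}
\item There are $C_{p_1,\dots,p_s}\in\QQ(t,q)$ such that, when all $n_i$ are large,
\[
P_n=\sum_{p_1,\dots,p_s}C_{p_1,\dots,p_s}\,\lambda_{1,p_1}^{n_1}\cdots\lambda_{s,p_s}^{n_s}.
\]
\item When all $n_i$ are large, $\dim_K\Kh(L_n;K)$ is a polynomial in $n$, of degree at most $\lfloor k_i/2\rfloor$ in $n_i$.
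\item If $s=1$, the homological width of $L_n$ is a linear function of $n$ for $n\gg0$.
\item One positive integer annihilates the torsion of $\Kh(L_n;\ZZ)$ for all $n\in\NN^s$.
\end{enumerate}
\end{theorem}

The basic examples are the torus links $T(k,m)$ with $k$ fixed. They form $k$ twist families, one for each residue of $m$ modulo $k$.

\begin{corollary}\label{cor.intro4}
Fix $k$ and a field $K$.
\begin{enumerate}
\item For $m\gg0$, the Poincar\'e polynomials of $\Kh(T(k,m);K)$ satisfy the linear recurrence of step $k$ whose characteristic roots are
\[
t^{2p(k-p)}q^{k(k-1)+2p(k-p+1)},\qquad 0\le p\le k/2 .
\]
\item For $m\gg0$ in a fixed residue class modulo $k$, the total rank is a polynomial in $m$ of degree at most $\lfloor k/2\rfloor$, and the width is linear in $m$.
\item Only finitely many cyclic groups are direct summands of the groups $\Kh(T(k,m);\ZZ)$, $m\ge0$.
\end{enumerate}
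\end{corollary}

No root can be omitted in (1); see Example \ref{ex.torus}. Part (3) is in the spirit of the conjectures of Przytycki and Sazdanovi\'c \cite{PS} relating torsion to the braid index.

The variables $x_{i,p}$ act through chain maps from the identity braid to the full twist. Maps of this kind were introduced, under the name of eigenmaps, by Elias and Hogancamp \cite{EH}. They constructed them for the full twist of Soergel bimodules and used their cones to diagonalize it. Gorsky, Negu\c t and Rasmussen \cite{GNR} proposed to view the full twist as an ample line bundle and to study the graded algebra of maps into its powers. Hogancamp \cite{Ho} found a polynomial action on the stable limit. These are the closest earlier works, and Section \ref{sec.one} borrows their point of view. We need eigenmaps over $\ZZ$ in Bar-Natan's category. We deduce them from a theorem of Ren \cite{Re} on the links $T(k,k)$, which is the one input beyond the foundations of the theory.

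Our arguments do not say how large $n$ must be. Left-handed twists are covered by taking mirror images. When both kinds of twist are present, Theorem \ref{thm.intro3}(1)--(2) can fail, and we prove only a polynomial bound on the rank (Proposition \ref{prop.mixed}).

\section{Preliminaries}\label{sec.prel}

We recall the local form of Khovanov homology from \cite{BN1,BN2} and fix our gradings.

\begin{definition}
A \emph{$(k,d)$-diagram} is a crossingless tangle with $k$ endpoints on top and $d$ on the bottom. The product $XY$ puts $X$ on top of $Y$, and $\bar X$ is the reflection of $X$ in a horizontal line. A \emph{through strand} is an arc from top to bottom. A \emph{cup diagram} is a $(k,d)$-diagram with no circles and with $d$ through strands.
\end{definition}

Let $\one_k$ be the identity diagram. Let $U_i$ be the $(k,k-2)$ cup diagram that joins the top points $i$ and $i+1$, and put $e_i=U_i\bar U_i$. A $(k,k-2p)$ cup diagram is a product of $p$ diagrams of the form $U_i$. A $(k,k)$-diagram with no circles and $d$ through strands has the form $D\bar E$, where $D$ and $E$ are $(k,d)$ cup diagrams. The number of through strands of a product is at most that of either factor.

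Diagrams are the objects of Bar-Natan's category of dotted cobordisms over $\ZZ$, for the Frobenius algebra $\ZZ[x]/(x^2)$. We work with bounded complexes of sums of shifted diagrams, up to homotopy. Those made of $(k,k)$-diagrams form the category $\K_k$. The letters $t$ and $q$ also denote the upward shifts of the homological and quantum degrees. We write $\Hom^{h,j}(X,Y)$ for the homotopy classes of chain maps that raise the bidegree by $(h,j)$, and call such maps \emph{homogeneous}. The product of diagrams extends to complexes, and is written $\otimes$ on morphisms. It preserves cones in each variable. If $f$ has even homological degree, then $f\otimes1$ and $1\otimes g$ commute, with no sign.

The braid generators are represented by the complexes
\[
\sigma_i=(\one_k\longrightarrow tq\,e_i),\qquad \sigma_i^{-1}=(t^{-1}q^{-1}e_i\longrightarrow\one_k),
\]
whose differentials are saddles. We use four standard facts.

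\begin{itemize}
\item[(K1)] A circle can be replaced by $q\emptyset\oplus q^{-1}\emptyset$. Hence every complex is an iterated cone of shifted diagrams without circles.

\item[(K2)] The normalized complex of an oriented tangle is an isotopy invariant, up to homotopy equivalence. To normalize a crossing $\sigma_i^{-1}$, multiply it by $q^{-1}$ if its strands point the same way, and by $tq^2$ if they do not. The complexes $\sigma_i^{\pm1}$ are mutually inverse and satisfy the braid relations.

\item[(K3)] Let $A$ be a diagram with $2m$ endpoints and $X$ a complex with the same endpoints. Then $\Hom^{*,*}(A,X)$ is $q^{-m}$ times the homology of the closed complex obtained by gluing $\bar A$ to $X$ along all endpoints. In particular, if $A$ and $A'$ are diagrams without circles, then $\Hom^{0,*}(A,A')$ lives in quantum degrees $\le0$. Its part of degree $0$ is $\ZZ\cdot1_A$ if $A=A'$, and zero otherwise.

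\item[(K4)] The complex of a mirror diagram is the dual complex, and the dual of a saddle map is the map of the reversed saddle. Thus there are natural exact sequences
\[
0\to\Ext(\Kh^{h+1,j}(L),\ZZ)\to\Kh^{-h,-j}(L^*)\to\Hom(\Kh^{h,j}(L),\ZZ)\to0 .
\]
Over a field, $\Kh^{-h,-j}(L^*)$ is dual to $\Kh^{h,j}(L)$.
\end{itemize}

Let $F_k=(\sigma_1^{-1}\cdots\sigma_{k-1}^{-1})^k$ be the left-handed full twist, with $F_k=\one_k$ for $k\le1$. This complex lives in homological degrees $\le0$, and its term of degree $0$ is $\one_k$. The inclusion of that term is a chain map $\iota_k\colon\one_k\to F_k$.

\begin{lemma}\label{lem.twist}
\leavevmode
\begin{enumerate}
\item $F_kU_i\simeq t^{2-2k}q^{-2k}\,U_iF_{k-2}$.
\item $\Cone(\iota_d)$ is homotopy equivalent to a complex whose diagrams have at most $d-2$ through strands. For $d\le1$ it is contractible.
\item For a $(k,d)$ cup diagram $D$ and $n\ge0$, the group $\Hom^{0,0}(D,DF_d^n)$ is infinite cyclic, generated by $1_D\otimes\iota_d^{\otimes n}$. This class remains nonzero with coefficients in any field.
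\end{enumerate}
\end{lemma}

\begin{proof}
The two tangles in (1) are isotopic. Orient all strands of $F_k$ upward except the $i$-th. That strand takes part in $2k-2$ crossings, and there are $(k-1)(k-2)$ others. So (K2) gives
\[
(tq^2)^{2k-2}q^{-(k-1)(k-2)}F_kU_i\simeq q^{-(k-2)(k-3)}U_iF_{k-2},
\]
which is (1).

The cone in (2) is equivalent to the quotient $F_d/\one_d$. Each smoothing in this quotient has a factor $e_i$.

For (3), consider the complex of maps of quantum degree $0$ from $D$ to $DF_d^n$. It vanishes in positive homological degrees, and its term of degree $0$ is $\ZZ\cdot1_D$. Its term of degree $-1$ consists of maps $D\to q^{-1}De_i$. These are zero by (K3), since $De_i$ has no circles.
\end{proof}

For $0\le p\le k/2$, put
\begin{gather*}
h_{k,p}=2p(k-p),\qquad j_{k,p}=k^2-2k+2p+h_{k,p},\\
w_{k,p}=(-h_{k,p},\,-h_{k,p}-2p).
\end{gather*}
Note that $w_{k,p}=w_{k-2,p-1}-(2k-2,2k)$ for $p\ge1$.

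Let $T(k,k)$ be the closure of the right-handed full twist, with all strands oriented the same way, and let $O$ be the unknot. Inserting $e_{k-1}$ in this closure gives a diagram of $T(k-2,k-2)\sqcup O$. The saddle $e_{k-1}\to\one_k$ is then a cobordism from that link to $T(k,k)$. It does not respect the chosen orientations, which accounts for the change of degree below. We quote the part of Ren's theorem that we need.

\begin{theorem}[{Ren \cite[Theorem 2.1]{Re}}]\label{thm.Ren}
Let $0\le p\le k/2$, and take integer coefficients.
\begin{enumerate}
\item $\Kh^{h,j}(T(k,k))=0$ if $h\ge h_{k,p}$, $j\le j_{k,p}$ and $(h,j)\ne(h_{k,p},j_{k,p})$.
\item If $p\ge1$, the saddle induces an isomorphism
\[
\Kh^{h_{k-2,p-1},\,j_{k-2,p-1}-1}\big(T(k-2,k-2)\sqcup O\big)\longrightarrow\Kh^{h_{k,p},\,j_{k,p}}\big(T(k,k)\big).
\]
\end{enumerate}
\end{theorem}

The part of a link that lies outside a box will enter only through the following notion.

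\begin{definition}
Let $\Lambda$ be a commutative Noetherian ring. An \emph{admissible functor} on $\K_k$ over $\Lambda$ assigns a finitely generated $\Lambda$-module $H(X)$ to each complex $X$, and a $\Lambda$-linear map to each homogeneous morphism, compatibly with sums and composition. For each homogeneous $f\colon X\to Y$, we require the sequence
\[
H(X)\to H(Y)\to H(\Cone f)\to H(X)\to H(Y)
\]
to be exact.
\end{definition}

For instance, one may place $X$ in a box of a link diagram and take the total homology of the resulting complex, with coefficients in $\Lambda$.

\section{Twists in a single region}\label{sec.one}

In this section we construct the variables and prove finite generation for one box. We begin by turning Theorem \ref{thm.Ren} into a statement about chain maps. Put
\[
V_{k,p}=\Hom^{w_{k,p}}(\one_k,F_k).
\]

\begin{proposition}\label{prop.eigen}
For $0\le p\le k/2$, the group $V_{k,p}$ is infinite cyclic. Let $\alpha$ be a generator, and let $D$ be a $(k,d)$ cup diagram with $d=k-2p$. Then there is a homogeneous homotopy equivalence $\theta\colon F_kD\to DF_d$ such that
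\[
\theta\circ(\alpha\otimes1_D)=1_D\otimes\iota_d .
\]
\end{proposition}

\begin{proof}
We use induction on $p$. The case $p=0$ is Lemma \ref{lem.twist}(3), with $D=\one_k$. Let $p\ge1$, and abbreviate $h=h_{k-2,p-1}$, $j=j_{k-2,p-1}$ and $w=w_{k-2,p-1}$. For $U=U_i$, consider the maps
\begin{equation}\label{eq.zigzag}
V_{k,p}\longrightarrow\Hom^{w_{k,p}}(U,F_kU)\ \cong\ \Hom^{w}(U,UF_{k-2})\longleftarrow V_{k-2,p-1}.
\end{equation}
The left arrow is $f\mapsto f\otimes1_U$ and the right arrow is $g\mapsto1_U\otimes g$. The middle isomorphism comes from Lemma \ref{lem.twist}(1). We claim that both arrows are bijective. We shall use the identity
\begin{equation}\label{eq.closure}
\Hom^{h',j'}(\one_k,F_k)=\Kh^{h',\,j'-k^2+2k}(T(k,k)^*),
\end{equation}
which follows from (K2) and (K3).

Gluing $\bar U$ to $UF_{k-2}$ gives the closure of $F_{k-2}$ together with a separate circle. By (K3),
\[
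\Hom^{w}(U,UF_{k-2})=V_{k-2,p-1}\oplus\Hom^{w+(0,2)}(\one_{k-2},F_{k-2}),
\]
and the right arrow is the inclusion of the first summand. By \eqref{eq.closure}, the second summand is $\Kh^{-h,-j+2}(T(k-2,k-2)^*)$. It vanishes by (K4) and Theorem \ref{thm.Ren}(1), applied in the degrees $(h,j-2)$ and $(h+1,j-2)$. So the right arrow is bijective.

For the left arrow, suppose first that $i=k-1$. Tensoring a cobordism with $1_U$ attaches a band to it. Under (K3), the arrow is therefore induced by the saddle from the closure of $F_k$ to the closure of $F_ke_{k-1}$. In normalized degrees it is a map
\[
\Kh^{-h_{k,p},-j_{k,p}}\big(T(k,k)^*\big)\longrightarrow\Kh^{-h,-j+1}\big((T(k-2,k-2)\sqcup O)^*\big).
\]
For both groups the $\Ext$ term in (K4) vanishes, by Theorem \ref{thm.Ren}(1). Hence this map is the transpose of the isomorphism in Theorem \ref{thm.Ren}(2), and it is bijective.

For general $i$, the diagram $U_i$ is homotopy equivalent to a shift of $\beta U_{k-1}$ for some braid complex $\beta$. The full twist is central in the braid group, so we may choose an equivalence $\tau\colon F_k\beta\to\beta F_k$ of degree zero. Since $\beta$ is invertible, the equation $\tau\circ(f\otimes1_\beta)=1_\beta\otimes f'$ defines a bijection $f\mapsto f'$ of $V_{k,p}$. We then have
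\[
(\tau\otimes1_{U_{k-1}})\circ(f\otimes1_{\beta U_{k-1}})=1_\beta\otimes(f'\otimes1_{U_{k-1}}).
\]
As $1_\beta\otimes-$ is bijective on morphisms, the claim for $U_i$ follows from the claim for $U_{k-1}$.

By \eqref{eq.zigzag} and induction, $V_{k,p}\cong\ZZ$. Write $D=UD'$, where $D'$ is a $(k-2,d)$ cup diagram, and let $\theta_U\colon F_kU\to UF_{k-2}$ be the equivalence used in \eqref{eq.zigzag}. Then $\theta_U\circ(\alpha\otimes1_U)=1_U\otimes\alpha'$ for a generator $\alpha'$ of $V_{k-2,p-1}$. Let $\theta'$ be the equivalence given by induction for $\alpha'$ and $D'$. The map $\theta=(1_U\otimes\theta')\circ(\theta_U\otimes1_{D'})$ has the required property.
\end{proof}

For the rest of the section, write $F=F_k$ and $r=\lfloor k/2\rfloor$. Choose a generator $\alpha_p$ of $V_{k,p}$ for each $0\le p\le r$. All these maps have even homological degree.

\begin{lemma}\label{lem.commute}
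\leavevmode
\begin{enumerate}
\item For all $n$, the map $\alpha_p^{\otimes n}$ has infinite order, and it is nonzero with coefficients in any field.
\item $1_F\otimes\alpha_p=\alpha_p\otimes1_F$.
\item $\alpha_p\otimes\alpha_{p'}=\alpha_{p'}\otimes\alpha_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $D$ and $\theta$ as in Proposition \ref{prop.eigen}. Applying $\theta$ a total of $n$ times gives an equivalence $F^nD\to DF_d^n$ that carries $\alpha_p^{\otimes n}\otimes1_D$ to $1_D\otimes\iota_d^{\otimes n}$. So (1) follows from Lemma \ref{lem.twist}(3).

Since $F$ is invertible, the maps $f\mapsto1_F\otimes f$ and $f\mapsto f\otimes1_F$ are both isomorphisms from $V_{k,p}\cong\ZZ$ onto $\Hom^{w_{k,p}}(F,F^2)$. Hence $1_F\otimes\alpha_p=\varepsilon\,\alpha_p\otimes1_F$ with $\varepsilon=\pm1$. Precomposing with $\alpha_p$ gives $\alpha_p\otimes\alpha_p=\varepsilon\,\alpha_p\otimes\alpha_p$. By (1), $\varepsilon=1$. This proves (2), and then
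\[
\alpha_p\otimes\alpha_{p'}=(1_F\otimes\alpha_{p'})\circ\alpha_p=(\alpha_{p'}\otimes1_F)\circ\alpha_p=\alpha_{p'}\otimes\alpha_p. \qedhere
\]
\end{proof}

Let $H$ be an admissible functor on $\K_k$ over $\Lambda$. For a complex $X$, put
\[
M(X)=\bigoplus_{n\ge0}H(F^nX).
\]
This plays the part of the Rees module in \cite{BCH}. Let $x_p$ act on it through the maps $\alpha_p\otimes1\colon F^nX\to F^{n+1}X$. By Lemma \ref{lem.commute}(3), $M(X)$ becomes a graded module over $B=\Lambda[x_0,\dots,x_r]$, with each $x_p$ of degree one in $n$. The next statement is the key to the paper.

\begin{theorem}\label{thm.finite}
For every $X$ in $\K_k$, the $B$-module $M(X)$ is finitely generated.
\end{theorem}

\begin{proof}
Call $X$ \emph{finite} if $M(X)$ is finitely generated. A homogeneous map $f\colon X\to Y$ gives an exact sequence
\[
M(X)\to M(Y)\to M(\Cone f)\to M(X)\to M(Y).
\]
Its maps are $B$-linear, because $\alpha_p\otimes1$ commutes with maps of the form $1\otimes g$. Since $B$ is Noetherian, a cone of a map between finite complexes is finite. By (K1), it suffices to show that each diagram $A$ without circles is finite.

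We use induction on the number $d$ of through strands of $A$. By the induction hypothesis and (K1), every complex whose diagrams have fewer than $d$ through strands is finite. Write $A=D\bar E$ with $D$ and $E$ cup diagrams, and let $p=(k-d)/2$. By Proposition \ref{prop.eigen}, the cone $C$ of the map $\alpha_p\otimes1_A\colon A\to FA$ is equivalent to a shift of $D\,\Cone(\iota_d)\,\bar E$. Lemma \ref{lem.twist}(2) shows that $C$ is finite. For $d\le1$ it is contractible, which starts the induction.

Now consider the exact sequence
\[
M(A)\longrightarrow M(FA)\longrightarrow M(C).
\]
The middle term is the submodule $M(A)_{\ge1}$ of $M(A)$. In degree $n$, the first map is induced by $1_{F^n}\otimes\alpha_p\otimes1_A$. By Lemma \ref{lem.commute}(2), this equals $\alpha_p\otimes1_{F^nA}$. So the first map is multiplication by $x_p$, and $M(A)_{\ge1}/x_pM(A)$ embeds in the Noetherian module $M(C)$.

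The remaining piece $M(A)_0=H(A)$ is finitely generated over $\Lambda$. Therefore $M(A)/x_pM(A)$ is finitely generated over $B$. The module $M(A)$ lives in degrees $n\ge0$ and $x_p$ has degree one, so the graded Nakayama lemma shows that $M(A)$ is finitely generated.
\end{proof}

We can now treat the links $L_n$ when there is one box.

\begin{theorem}\label{thm.one}
Assume $s=1$.
\begin{enumerate}
\item For a commutative Noetherian ring $R$, the sum $\bigoplus_n\Kh(L_n^*;R)$ is a finitely generated graded $R[x_0,\dots,x_r]$-module, where $\deg x_p=(-\gamma_p,1)$.
\item The series $\prod_{p=0}^r(1-\lambda_pz)\cdot\sum_{n\ge0}P_nz^n$ is a polynomial in $z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $H(X)$ be the homology, with coefficients in $R$, of the complex obtained by placing $X$ in the box of $L^*$. The crossings outside the box are normalized as in $L^*$. In one full twist, $2ab$ crossings involve strands of opposite directions, and $k(k-1)-2ab$ do not. By (K2),
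\begin{equation}\label{eq.normalize}
\Kh(L_n^*;R)=\big(t^{2ab}q^{6ab-k(k-1)}\big)^nH(F^n).
\end{equation}
Since $w_{k,p}+(2ab,6ab-k(k-1))=-\gamma_p$, part (1) is Theorem \ref{thm.finite} with $X=\one_k$.

Take $R=K$ and reverse the signs of $h$ and $j$. By (K4), the Hilbert series of the module is then $\sum_nP_nz^n$, and $x_p$ has weight $\lambda_pz$. A finite graded free resolution gives (2).
\end{proof}

\section{Twists in several regions}\label{sec.several}

We return to an arbitrary number of boxes. Finite generation follows by applying Theorem \ref{thm.finite} to one box after another.

\begin{theorem}\label{thm.multi}
Let $R$ be a commutative Noetherian ring. Then $\bigoplus_{n\in\NN^s}\Kh(L_n^*;R)$ is a finitely generated graded module over $R[x_{i,p}\mid1\le i\le s,\ 0\le p\le k_i/2]$, where $\deg x_{i,p}=(-\gamma_{i,p},\epsilon_i)$.
\end{theorem}

\begin{proof}
For $X=(X_1,\dots,X_s)$ with $X_i$ in $\K_{k_i}$, let $H(X)$ be the homology, with coefficients in $R$, obtained by placing $X_i$ in the $i$-th box of $L^*$. For $0\le i\le s$, put
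\[
M_i(X)=\bigoplus_{n_1,\dots,n_i\ge0}H\big(F_{k_1}^{n_1}X_1,\dots,F_{k_i}^{n_i}X_i,X_{i+1},\dots,X_s\big).
\]
Let $x_{i,p}$ act through a generator of $V_{k_i,p}$ in the $i$-th box. This map has even homological degree, so it commutes with all maps applied in the other boxes. Thus $M_i(X)$ is a module over the polynomial ring $B_i$ in the variables of the first $i$ boxes.

The module $M_0(X)$ is finitely generated over $R$. Suppose that $M_{i-1}(X)$ is finitely generated over $B_{i-1}$ for all $X$. Then $X_i\mapsto M_{i-1}(X)$ is an admissible functor over $B_{i-1}$. Theorem \ref{thm.finite} shows that $M_i(X)$ is finitely generated over $B_i$. Finally, take $i=s$ and identity diagrams for $X$, and normalize each box as in \eqref{eq.normalize}.
\end{proof}

The shape of such a module is governed by the next lemma. It is the argument of \cite[Section 4]{BCH}, which we repeat because we need Hilbert functions as well as supports.

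\begin{lemma}\label{lem.Stanley}
Let $B$ be a polynomial ring over a field $K$, graded by a free abelian group, with homogeneous variables and finite-dimensional graded pieces. Let $N$ be a finitely generated graded $B$-module.
\begin{enumerate}
\item $N$ has the Hilbert function of a finite direct sum of shifts of rings $K[Z]$, where each $Z$ is a subset of the variables.
\item The support of $N$ is a finite union of translates of monoids, each generated by the degrees of a set of variables whose degrees are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $N$ as the quotient of a graded free module by a graded submodule, and replace the submodule by its initial module. This preserves the Hilbert function \cite[Section 15.2]{Ei}. The new quotient is a direct sum of shifts of rings $B/I$, with $I$ a monomial ideal.

Let $m$ be at least as large as every exponent in the minimal generators of $I$. For each monomial $u\notin I$ with all exponents at most $m$, let $Z_u$ be the set of variables whose exponent in $u$ equals $m$. Then $B/I=\bigoplus_uu\,K[Z_u]$ is a Stanley decomposition. This proves (1).

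For (2), we may now assume that $N=K[Z]$. Its support is also the support of the quotient of $K[Z]$ in which monomials of equal degree are identified. The graded pieces of this quotient have dimension at most one. Apply (1) to it. In each ring $K[Z']$ that occurs, distinct monomials have distinct degrees, so the degrees of the variables in $Z'$ are linearly independent.
\end{proof}

For a non-empty set $Z\subseteq\{0,\dots,\lfloor k_i/2\rfloor\}$ and $m\ge0$, let $\Sigma_{i,m}(Z)$ be the complete homogeneous symmetric polynomial of degree $m$ in the monomials $\lambda_{i,p}$, $p\in Z$. For $u\in\ZZ^2$, let $[u]$ be the monomial in $t,q$ with exponent $u$. We write $n\gg0$ to mean that all $n_i$ are large. Here is the main result in full.

\begin{theorem}\label{thm.shape}
Let $K$ be a field.
\begin{enumerate}
\item There are finitely many $u_\nu\in\ZZ^2$, $m_\nu\in\ZZ^s$ and non-empty sets $Z_{\nu,i}\subseteq\{0,\dots,\lfloor k_i/2\rfloor\}$ such that, for $n\gg0$,
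\begin{equation}\label{eq.main}
P_n=\sum_\nu\,[u_\nu]\prod_{i=1}^s\Sigma_{i,\,n_i-m_{\nu,i}}(Z_{\nu,i}).
\end{equation}
\item There are finitely many $u'_\nu\in\ZZ^2$, $m'_\nu\in\ZZ^s$ and non-empty sets $E_{\nu,i}\subseteq\{0,\dots,\lfloor k_i/2\rfloor\}$, with $\sum_i(|E_{\nu,i}|-1)\le2$, such that for $n\gg0$ the set $\supp P_n$ is the union over $\nu$ of the sets
\[
\Big\{u'_\nu+\sum_{i}\sum_{p\in E_{\nu,i}}c_{i,p}\gamma_{i,p}\ \Big|\ c_{i,p}\in\NN,\ \sum_{p\in E_{\nu,i}}c_{i,p}=n_i-m'_{\nu,i}\text{ for all }i\Big\}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Take the module of Theorem \ref{thm.multi} over $K$, and reverse the signs of $h$ and $j$. Then $\deg x_{i,p}=(\gamma_{i,p},\epsilon_i)$. By (K4), the strand of degree $n$ has Poincar\'e polynomial $P_n$.

Apply Lemma \ref{lem.Stanley}(1). A summand that contains no variable of the $i$-th box is concentrated in one value of $n_i$, so it contributes nothing for $n\gg0$. Each other summand has a generator of some degree $(u_\nu,m_\nu)$, and its strand of degree $n$ contributes the corresponding term of \eqref{eq.main}.

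Part (2) follows in the same way from Lemma \ref{lem.Stanley}(2). A linearly independent subset of $\ZZ^2\times\ZZ^s$ has at most $s+2$ elements, which gives the bound on the sets $E_{\nu,i}$.
\end{proof}

Put $\delta(h,j)=j-2h$. The \emph{homological width} of $L_n$ over $K$ is $1+\frac12(\max\delta-\min\delta)$, where the extrema are taken over $\supp P_n$.

\begin{corollary}\label{cor.evolution}
For $n\gg0$ the following hold.
\begin{enumerate}
\item $P_n=\sum_{p_1,\dots,p_s}C_{p_1,\dots,p_s}\lambda_{1,p_1}^{n_1}\cdots\lambda_{s,p_s}^{n_s}$, with coefficients in $\QQ(t,q)$ that do not depend on $n$.
\item $\dim_K\Kh(L_n;K)$ is a polynomial in $n$, of degree at most $\lfloor k_i/2\rfloor$ in $n_i$.
\item The width of $L_n$ is the maximum of finitely many affine functions of $n$. If $s=1$, it is linear in $n$, with an integer slope between $0$ and $\lfloor(k-1)^2/4\rfloor$.
\end{enumerate}
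\end{corollary}

\begin{proof}
For fixed $i$ the monomials $\lambda_{i,p}$ are distinct, so
\[
\Sigma_{i,m}(Z)=\sum_{p\in Z}\frac{\lambda_{i,p}^{m+|Z|-1}}{\prod_{p'\in Z\setminus\{p\}}(\lambda_{i,p}-\lambda_{i,p'})}.
\]
Substituting in \eqref{eq.main} gives (1). At $t=q=1$ the value of $\Sigma_{i,m}(Z)$ is $\binom{m+|Z|-1}{|Z|-1}$, which gives (2).

There is no cancellation in \eqref{eq.main}. Hence the maximum of $\delta$ on $\supp P_n$ is
\[
\max_\nu\Big(\delta(u_\nu)+\sum_i(n_i-m_{\nu,i})\max_{p\in Z_{\nu,i}}\delta(\gamma_{i,p})\Big),
\]
and the minimum is given by the analogous formula. This proves the first statement of (3). If $s=1$, both extrema are eventually linear in $n$, with slopes of the form
\begin{equation}\label{eq.delta}
\delta(\gamma_p)=k(k-1)-2ab-2p(k-1-p).
\end{equation}
It remains to note that $0\le p(k-1-p)\le\lfloor(k-1)^2/4\rfloor$ for $0\le p\le k/2$.
\end{proof}

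Since Theorem \ref{thm.multi} holds over $\ZZ$, it also controls torsion.

\begin{theorem}\label{thm.torsion}
There is a positive integer that annihilates the torsion of $\Kh(L_n;\ZZ)$ for all $n\in\NN^s$. Moreover, for each prime power $\ell^e$, Theorem \ref{thm.shape} remains true when the coefficient of $t^hq^j$ in $P_n$ is replaced by the number of summands $\ZZ/\ell^e$ in $\Kh^{h,j}(L_n;\ZZ)$.
\end{theorem}

\begin{proof}
Let $M$ be the module of Theorem \ref{thm.multi} over $\ZZ$. Its $\ZZ$-torsion is a submodule over a Noetherian polynomial ring. It is therefore finitely generated, and one positive integer annihilates it. By (K4), the torsion subgroups of $\Kh^{h,j}(L_n)$ and $\Kh^{1-h,-j}(L_n^*)$ are isomorphic. This proves the first statement.

Let $M[\ell]$ be the kernel of multiplication by $\ell$. The quotient
\[
(M[\ell]\cap\ell^{e-1}M)/(M[\ell]\cap\ell^eM)
\]
is a finitely generated graded module over $(\ZZ/\ell)[x_{i,p}]$. Its dimension in each degree is the number of summands $\ZZ/\ell^e$ of $M$ in that degree. Regrade it by $(h,j)\mapsto(1-h,-j)$ and repeat the proof of Theorem \ref{thm.shape}.
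\end{proof}

Corollary \ref{cor.intro4} follows from Theorem \ref{thm.one}, Corollary \ref{cor.evolution} and Theorem \ref{thm.torsion}. Indeed, the links $T(k,kn+c)$ with $0\le c<k$ fixed form a twist family with $a=k$ and $b=0$.

\begin{remark}
The twists must turn the same way. Inserting $n_1$ right-handed and $n_2$ left-handed full twists in the closure of the trivial two-strand braid gives $T(2,2n_1-2n_2)$. For $n_1\ne n_2$ its rational homology has dimension $2|n_1-n_2|+2$, which is not a polynomial for $n\gg0$.
\end{remark}

The bound on the degree does survive. Define $L_n$ for all $n\in\ZZ^s$ by letting negative entries stand for left-handed twists.

\begin{proposition}\label{prop.mixed}
For each field $K$ there is a constant $C$ such that
\[
\dim_K\Kh(L_n;K)\le C\prod_{i=1}^s(1+|n_i|)^{\lfloor k_i/2\rfloor}\qquad\text{for all }n\in\ZZ^s .
\]
\end{proposition}

\begin{proof}
Work over $K$ and remove all circles by (K1). By (K3), there is an additive functor to vector spaces that sends each shifted diagram to $K$ and each cobordism of negative degree to zero. Applying it to a complex $X$ and taking homology gives an admissible functor $H$. By Gaussian elimination \cite{BN2}, $X$ is equivalent to a complex in which no entry of the differential is a nonzero multiple of an identity. That complex has exactly $\dim_KH(X)$ diagrams.

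By Theorem \ref{thm.finite}, $F_k^n$ is therefore equivalent to a complex with $O((1+n)^{\lfloor k/2\rfloor})$ diagrams, none with circles. The same holds for the dual complex, which represents $n$ right-handed twists. Insert these complexes in the boxes of $L$. Each choice of one diagram per box contributes a subquotient of bounded dimension to the resulting complex.
\end{proof}

\begin{example}\label{ex.torus}
Let $L_n=T(k,kn)$, so that $a=k$ and $b=0$. By Lemma \ref{lem.commute}(1), the class $\alpha_p^{\otimes n}$ is nonzero over every field. Using (K3), (K4) and \eqref{eq.normalize}, we find that
\begin{equation}\label{eq.vertex}
n\gamma_p-(0,k)\in\supp P_n\qquad\text{for all }n\text{ and all }0\le p\le k/2 .
\end{equation}
Together with \eqref{eq.delta} and Corollary \ref{cor.evolution}(3), this shows that the width of $T(k,kn)$ equals $\lfloor(k-1)^2/4\rfloor\,n$ plus a constant for $n\gg0$.

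The points $\gamma_p$ lie on a parabola. So for each $p$ there is a linear form $\phi$ with $\phi(\gamma_p)>\phi(\gamma_{p'})$ for all $p'\ne p$. Suppose that $C_p=0$ in Corollary \ref{cor.evolution}(1). Clearing denominators would bound $\phi$ on $\supp P_n$ by $n\max_{p'\ne p}\phi(\gamma_{p'})+O(1)$, which contradicts \eqref{eq.vertex}. Hence every $\lambda_p$ occurs, and the order of the recurrence cannot be lowered. For small $k$ the characteristic roots are
\[
\begin{array}{c|l}
k=2& q^2,\quad t^2q^6\\
k=3& q^6,\quad t^4q^{12}\\
k=4& q^{12},\quad t^6q^{20},\quad t^8q^{24}\\
k=5& q^{20},\quad t^8q^{30},\quad t^{12}q^{36}.
\end{array}
\]

Finally, take $L_n=T(2,2n+1)$, whose homology was computed in \cite{Kh}. Over $\QQ$ and for $n\ge1$, formula \eqref{eq.main} takes the form
\[
P_n=q^{-1}\,\Sigma_n(\{0,1\})+q\,\Sigma_n(\{0\})+t^3q^9\,\Sigma_{n-1}(\{0,1\}).
\]
The summands $\ZZ/2$ of the integral homology are counted by $t^3q^7\,\Sigma_{n-1}(\{0,1\})$.
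\end{example}

\end{document}
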